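\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\sbar}{\bar\sigma}
\newcommand{\B}{\mathsf{B}}

\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{remark}{Remark}

\title[The degenerate nonlinear Boltzmann equation]{Sharp rates of convergence to equilibrium for the degenerate nonlinear Boltzmann equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Boltzmann equation; Convergence to equilibrium; Degenerate hypocoercivity; Geometric control condition; Free path lengths. MSC 35Q20, 35B40, 82C40}

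\begin{document}

\begin{abstract}
We consider the Boltzmann equation for hard spheres on the three-dimensional torus, with the collision operator multiplied by a bounded function $\sigma(x)\geq0$ which may vanish on most of the domain. For linear models conserving only mass, Evans and Moyano, and then Dietert, H\'erau, Hutridurga and Mouhot, obtained quantitative relaxation under a geometric control condition. We treat the nonlinear equation, with no geometric condition. As soon as $\sigma>0$ on a set of positive measure, small perturbations of a Maxwellian exist globally and relax at the rate $1/t$, with constructive constants which depend on $\sigma$ only through its mean and its supremum. The same rate holds for every solution, however large, which stays below a suitable Gaussian. We also find the leading term of the solution for large times, and prove that relaxation in $L^1$ takes place at the rate $t^{-\alpha}$ if and only if the probability of a free flight of duration $t$ is $O(t^{-\alpha})$. In particular the rate $1/t$ is optimal.
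\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

This article concerns a gas of hard spheres whose particles collide in only part of the space. Its density $F=F(t,x,v)\ge0$ solves
\begin{equation}\label{eq:main}
\left\{\begin{array}{ll}
\partial_tF+v\cdot\nabla_xF=\sigma(x)\,Q(F,F), & \textrm{in }(0,\infty)\times\T^3\times\R^3,\\
F|_{t=0}=F_0, & \textrm{in }\T^3\times\R^3,
\end{array}\right.
\end{equation}
where $\T^3=\R^3/\Z^3$ and
\[
Q(F,F)=\int_{\R^3}\int_{\mathbb S^2}\B\,(F'F'_*-FF_*)\ud\omega\ud v_*,\qquad \B=|(v-v_*)\cdot\omega|.
\]
As usual $F_*,F',F'_*$ are the values of $F$ at $v_*$, at $v'=v-((v-v_*)\cdot\omega)\omega$ and at $v'_*=v+v_*-v'$. Our only assumption on $\sigma$ is
\begin{equation}\label{eq:sigma}
\sigma\in L^\infty(\T^3),\qquad\sigma\geq0,\qquad\sbar:=\int_{\T^3}\sigma\ud x>0.
\end{equation}
Mass, momentum and energy are conserved, and every global Maxwellian is a steady state. After a rescaling, which multiplies $\sigma$ by a constant, we may suppose that for some $\bar v\in\R^3$
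\begin{equation}\label{eq:moments}
\iint(1,v,|v|^2)(F_0-\mu)\ud x\ud v=0,\qquad\mu(v)=(2\pi)^{-3/2}e^{-|v-\bar v|^2/2}.
\end{equation}
The question is whether collisions in $\{\sigma>0\}$ bring the whole gas to $\mu$, and how fast.

This question has been studied with $Q$ replaced by a linear scattering operator which conserves only mass. There the central notion is the following one, which comes from the control of waves \cite{BLR}.

\begin{defn}\label{def:GCC}
The function $\sigma$ satisfies the geometric control condition (GCC) on a set of velocities $V$ if, for some $T,\kappa>0$, one has $\int_0^T\sigma(x-sv)\ud s\geq\kappa$ for all $(x,v)\in\T^3\times V$.
\end{defn}

For scattering models the GCC is equivalent to exponential relaxation \cite{BS2,HL}. Evans and Moyano \cite{EM} made the rate explicit by means of Doeblin's theorem, and a general quantitative theory was then built in \cite{DHHM}.

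Three things separate \eqref{eq:main} from these models. The linearised equation has five conservation laws and does not preserve positivity. The GCC fails on $V=\R^3$ as soon as $\sigma$ vanishes on an open set, because of slow particles. Finally, for the same reason, the solution need not converge at all in the $L^\infty$ norms used to control $Q$. Our goal is to overcome these difficulties for every $\sigma$ satisfying \eqref{eq:sigma}, and to find the exact rate.

\subsection{Main results}

We fix $\beta>4$ and write
\[
F=\mu+\sqrt\mu\,f,\qquad w(v)=\jp v^\beta=(1+|v|^2)^{\beta/2},\qquad\|f\|=\|wf\|_{L^\infty(\T^3\times\R^3)}.
\]
Let $\nu(v)=2\pi\int|v-v_*|\mu_*\ud v_*$ be the collision frequency, which is comparable to $\jp v$. We set
\[
E(t,x,v)=\exp\Big(-\nu(v)\int_0^t\sigma(x-sv)\ud s\Big),\qquad p(t)=\iint E(t,x,v)\mu(v)\ud x\ud v.
\]
Thus $p(t)$ is the probability that a particle of the gas at equilibrium has no collision during a time $t$. Mild solutions are defined in Section \ref{sec:mild}.

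\begin{thm}\label{thm:small}
Assume \eqref{eq:sigma}. There are $\eps_0,C>0$, computable from $\beta$, $|\bar v|$, $\sbar$ and $\|\sigma\|_\infty$ alone, with the following property. If $F_0\geq0$ satisfies \eqref{eq:moments} and $\eps:=\|f_0\|\leq\eps_0$, then \eqref{eq:main} has a unique global mild solution. For all $t\geq0$ and almost all $(x,v)$,
\begin{equation}\label{eq:decay}
w(v)|f(t,x,v)|\leq C\eps\Big(E(t/2,x,v)+\frac1{1+t}\Big),\qquad\int_{\R^3}\jp\xi|f(t,x,\xi)|\ud\xi\leq\frac{C\eps}{1+t}.
\end{equation}
\end{thm}

\begin{remark}
The density, velocity and temperature therefore converge uniformly on $\T^3$ at the rate $1/t$. The set $\{\sigma>0\}$ may be arbitrarily small, disconnected, or without interior. The condition $\sbar>0$ is necessary, since for $\sigma=0$ every function of $v$ is stationary.
\end{remark}

Smallness is needed only to construct a bounded solution.

\begin{thm}\label{thm:large}
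Assume \eqref{eq:sigma} and \eqref{eq:moments}. Let $F$ be any global mild solution of \eqref{eq:main} with $\sup_{t\geq0}\|f(t)\|<\infty$. Then \eqref{eq:decay} holds with $\eps=1$ and a constant $C$ depending on the solution.
\end{thm}

To describe the solution for large times, we introduce the damped free flow
\[
U(t)g(x,v)=E(t,x,v)\,g(x-tv,v),
\]
and the orthogonal projection $\Pi$ of $L^2(\T^3\times\R^3)$ onto the five-dimensional space $\mathcal N=\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}\sqrt\mu$. We shall see that $p(t)=O(1/t)$ for every $\sigma$, so the next theorem always applies with $\alpha=1$.

\begin{thm}\label{thm:sharp}
Assume \eqref{eq:sigma}, let $\alpha\geq1$ and put $\theta=1/(1+\alpha)$.
\begin{itemize}
\item[(i)] Suppose that $p(t)\leq C_0(1+t)^{-\alpha}$. Then the solutions of Theorem \ref{thm:small} satisfy
\begin{align}
\|F(t)-\mu\|_{L^1}&\leq C\eps(1+t)^{-\alpha},\label{eq:rate}\\
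\big\|F(t)-\mu-\sqrt\mu\,(I-\Pi)U(t)f_0\big\|_{L^1}&\leq C\eps(1+t)^{-\alpha-\theta},\label{eq:profile}
\end{align}
where $C$ now also depends on $\alpha$ and $C_0$. The same holds for the solutions of Theorem \ref{thm:large}, with $\eps=1$ and $C$ depending on the solution.
\item[(ii)] Under the same assumption, let $F_0=\mu\,\big(1+a\operatorname{sgn}((v_1-\bar v_1)(v_2-\bar v_2))\big)$ with $a>0$ small. Then
\begin{equation}\label{eq:lower}
\|F(t)-\mu\|_{L^1}\geq a\,p(2t)-Ca(1+t)^{-\alpha-\theta}.
\end{equation}
\item[(iii)] All the solutions of Theorem \ref{thm:small} satisfy $\|F(t)-\mu\|_{L^1}=O(t^{-\alpha})$ if and only if $p(t)=O(t^{-\alpha})$.
\end{itemize}
\end{thm}

\begin{remark}
In \eqref{eq:profile}, $U(t)f_0$ is the part of the initial perturbation carried by particles which have not yet collided. The term $-\Pi U(t)f_0$ shifts the parameters of the Maxwellian, to compensate for the mass, momentum and energy which these particles withhold from the rest of the gas.
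\end{remark}

We compute the exponent in three regimes.
\begin{description}
\item[(R1)] $\sigma$ vanishes on a slab $\{x:\operatorname{dist}(k\cdot x-b,\Z)<\delta\}$, with $k\in\Z^3\setminus\{0\}$, $b\in\R$ and $\delta>0$. This is the case when $\sigma$ is supported in a ball of radius less than $1/2$.
\item[(R2)] $\sigma$ satisfies the GCC on $V=\mathbb S^2$ and vanishes on some ball.
\item[(R3)] $\sigma(x)$ is comparable to $\operatorname{dist}(x,x_0)^m$, for some $x_0\in\T^3$ and $m>0$.
\end{description}

\begin{cor}\label{cor}
Assume \eqref{eq:sigma}. Let $\alpha=1$ in regime \textbf{(R1)}, $\alpha=3$ in regime \textbf{(R2)}, and $\alpha=3+6/m$ in regime \textbf{(R3)}. Then \eqref{eq:rate} and \eqref{eq:profile} hold, and there are arbitrarily small data for which $\liminf_{t\to\infty}t^\alpha\|F(t)-\mu\|_{L^1}>0$.
\end{cor}

\subsection{Previous works: the Boltzmann equation, degenerate hypocoercivity and free path lengths}

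\subsubsection{The Boltzmann equation when $\sigma$ is strictly positive}
For $\sigma=1$, exponential stability of Maxwellians on the torus is due to Ukai \cite{Ukai}. The passage from $L^2$ to $L^\infty$ estimates through Duhamel's formula, which we adapt in Lemma \ref{lem:mix}, is due to Vidav \cite{Vidav} and Guo \cite{Guo}. From the theory of large-amplitude solutions \cite{DHWY,DW} we borrow the use of the nonlinear loss term as a damping.

For large data, convergence without a rate was obtained by compactness in \cite{Des,Ark,Lions}, and Section \ref{sec:large} follows that scheme. Rates conditional on a priori bounds were proved in \cite{DV,GMM} for smooth solutions, and recently in \cite{HJKLP,Lee} at low regularity. Theorem \ref{thm:large} is a result of this kind. Observability inequalities for free transport are used to control the hydrodynamic fields in \cite{Tran,Lee}, where they are proved by Fourier series in $x$.

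Linear equations with several conservation laws and a confining potential are treated in \cite{CDHMMS}. He, Ji and Li \cite{HJL} prove algebraic decay for a linearised Boltzmann equation on $\R^3$ in which the collision strength is positive everywhere but tends to zero at infinity.

\subsubsection{Results when $\sigma$ can vanish}
Desvillettes and Salvarani \cite{DS} proved algebraic decay for a scattering model in which $\sigma$ has isolated zeros, as in \textbf{(R3)}. Bernard and Salvarani \cite{BS1} gave an example where the decay in $L^2$ cannot be faster than $t^{-1/2}$, and suggested that the distribution of exit times governs the rate. Theorem \ref{thm:sharp} establishes this principle for the nonlinear equation.

Exponential decay is characterised in \cite{BS2,HL} and quantified in \cite{EM,DHHM}. The last three papers allow external potentials, and \cite{DHHM} covers Fokker--Planck operators and general boundary conditions. When the GCC fails, \cite{HL,DHHM} give convergence without a rate. A collision frequency which degenerates in $v$ rather than in $x$ is studied in \cite{LM}. All these works concern linear operators which conserve only mass. We know of no earlier stability result for \eqref{eq:main} with $\sigma$ vanishing on an open set.

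\subsubsection{Free path lengths}
For periodic spherical obstacles the free path length has a tail of order $1/t$ \cite{BGW,GW}; see \cite{NSV} for precise asymptotics. Lemma \ref{lem:depth} is a version of the upper bound which holds for measurable obstacles, from every starting point, and locally in velocity. The exponent $3$ in \textbf{(R2)} is produced by slow particles, as it is for a collisionless gas between diffusely reflecting walls \cite{AG,KLT}.

\subsection{Strategy and Outline}

The first ingredient is that two points $(s,y)$ and $(t,z)$ of $\R\times\T^3$ are joined by a whole lattice of velocities, $(z-y+\Z^3)/(t-s)$. In \cite{EM} the winding of trajectories around the torus gives a Doeblin lower bound. We use it to compare local Maxwellians: if two of them agree on a lattice, they are equal. This controls all five hydrodynamic fields on $\{\sigma>0\}$, whatever the shape of that set.

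The second ingredient is a norm $[\,\cdot\,]$ which is weak enough to decay along the damped free flow, and strong enough to control the gain term. The linearised flow at a large time is small as a map from $\|\cdot\|$ to $[\,\cdot\,]$. We combine this with a splitting of the solution according to whether a particle has collided since time $t/2$. For $H(t)=\sup_{s\geq t}[f(s)]$ this gives $H(t)\leq\frac14H(t/2)+C\eps/t$, which we iterate.

Section \ref{sec:mild} contains the collision estimates and the local theory. Theorems \ref{thm:small} and \ref{thm:large} are proved in Sections \ref{sec:small} and \ref{sec:large}. In Section \ref{sec:sharp} we deduce Theorem \ref{thm:sharp} by duality, and then Corollary \ref{cor}. Section \ref{sec:comments} discusses the rates.

\section{Mild solutions to the degenerate Boltzmann equation}\label{sec:mild}

Unless stated otherwise, $C$ and $c$ denote positive constants computable from $\beta,|\bar v|,\sbar,\|\sigma\|_\infty$. Pointwise inequalities hold almost everywhere, and $\|\cdot\|_2$ is the norm of $L^2(\T^3\times\R^3)$. Set
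\begin{gather*}
\Gamma^+(f,g)=\iint\B\sqrt{\mu_*}\,f'g'_*\ud\omega\ud v_*,\qquad Rf=2\pi\int|v-v_*|\sqrt{\mu_*}\,f_*\ud v_*,\\
Kf=2\Gamma^+(f,\sqrt\mu)-\sqrt\mu\,Rf,\qquad L=\nu-K,\qquad\Gamma(f)=\Gamma^+(f,f)-fRf.
\end{gather*}
The form $\Gamma^+$ is symmetric, because under $\B\ud\omega$ the point $v'$ is uniformly distributed on the sphere with diameter $[v,v_*]$, and $v'_*$ is its antipode.

We use the following classical facts \cite{CIP}. The operator $K$ is bounded and symmetric on $L^2(\R^3)$, the kernel of $L$ is $\mathcal N$, and $\Gamma(f)$ is orthogonal to $\mathcal N$. If $\mathbf P$ is the orthogonal projection of $L^2(\R^3)$ onto $\mathcal N$, then
\begin{equation}\label{eq:gap}
\int gLg\ud v\geq\lambda\int\nu|g-\mathbf Pg|^2\ud v,
\end{equation}
with a constructive $\lambda>0$ \cite{BM,Mouhot}.

We treat \eqref{eq:main} and its linearisation together by writing
\begin{equation}\label{eq:f}
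\partial_tf+v\cdot\nabla_xf+\sigma\nu f=\sigma h,\qquad h=Kf+\iota\,\Gamma(f),\qquad\iota\in\{0,1\}.
\end{equation}

\begin{defn}
A solution of \eqref{eq:f} on an interval $J$ is a measurable function, with $\|f(t)\|$ locally bounded on $J$, such that for all $t_0\leq t$ in $J$
\begin{equation}\label{eq:duhamel}
f(t)=U(t-t_0)f(t_0)+\int_0^{t-t_0}U(s)\big(\sigma h(t-s)\big)\ud s.
\end{equation}
A mild solution of \eqref{eq:main} is a function $F=\mu+\sqrt\mu f\geq0$, where $f$ is a solution with $\iota=1$.
\end{defn}

Solutions satisfy \eqref{eq:f} along almost every characteristic, and $\Pi f(t)$ is constant. We shall often use that
\begin{equation}\label{eq:exact}
\int_0^\infty\nu(v)\sigma(x-sv)E(s,x,v)^\gamma\ud s\leq1/\gamma,\qquad\gamma>0.
\end{equation}

For $\iota=0$ we write $f(t)=S(t)f_0$. The semigroup $S(t)$ is defined on $L^2$ as the perturbation of $U(t)$ by the bounded operator $\sigma K$, and $S(t)\Pi=\Pi S(t)=\Pi$. By \eqref{eq:gap}, solutions with $\iota=0$ satisfy
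\begin{equation}\label{eq:energy}
\|f(t)\|_2^2+2\lambda\int_{t_0}^tD(s)\ud s\leq\|f(t_0)\|_2^2,\qquad D=\iint\sigma\nu|f-\mathbf Pf|^2\ud x\ud v.
\end{equation}

\subsection{Estimates on the collision operator}

The weak norm announced above is
\[
[g]=\operatorname*{ess\,sup}_{x\in\T^3}\ \sup_{v\in\R^3}\int_{B(v,1)}\frac{w(\xi)|g(x,\xi)|}{|\xi-v|}\ud\xi.
\]
Covering $\R^3$ by unit balls and using $\beta>4$, we see that
\begin{equation}\label{eq:easy}
[g]\leq2\pi\|g\|,\qquad\int\jp v|g|\ud v\leq C[g],\qquad|Rg|\leq C\nu\,[g],\qquad\|\Pi g\|\leq C[g].
\end{equation}

\begin{lemma}\label{lem:coll}
We have
\begin{equation}\label{eq:gain}
\|\Gamma^+(f,g)\|\leq C[f]\,\|g\|,\qquad\|Kf\|\leq C[f].
\end{equation}
Moreover, for almost every $x$,
\begin{align}
\sup_v|Kf|&\leq C\|f(x,\cdot)\|_{L^2_v},\qquad\|\Gamma(f)\|_{L^\infty_v}\leq C\|f\|\,\|f(x,\cdot)\|_{L^2_v},\label{eq:L2Linf}\\
\int w^{-1}|\Gamma(f)|\ud v&\leq C[f]\int\nu w^{-1}|f|\ud v.\label{eq:GammaL1}
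\end{align}
\end{lemma}

\begin{proof}
With $z=v'-v$ and $y=v'_*-v$, Carleman's representation reads
\[
\Gamma^+(f,g)(v)=2\int_{\R^3}\frac{f(v+z)}{|z|}\int_{z^\perp}\sqrt\mu(v+y+z)\,g(v+y)\ud y\ud z.
\]
Conservation of energy gives $w(v)\leq C(w'+w'_*)$. Since $z=v_*-v'_*$, we also have $1/w'_*\leq Cw_*/w(z)$. The integral of $w\sqrt\mu$ over an affine plane is bounded independently of the plane. Hence
\[
w(v)|\Gamma^+(f,g)(v)|\leq C\|g\|\int\Big(\frac1{w(z)}+\frac1{w(v+z)}\Big)\frac{(w|f|)(v+z)}{|z|}\ud z.
\]
The region $|z|\leq1$ contributes at most $2[f]$ to the integral. The rest contributes at most $C[f]$, by a covering with unit balls. With \eqref{eq:easy} this proves \eqref{eq:gain}.

The inner integral in Carleman's representation is also at most $C\|g\|\exp(-(v\cdot z/|z|+|z|)^2/5)$. In polar coordinates we see that this function, divided by $|z|$, has $L^2(\ud z)$ norm at most $C\|g\|$. So $|\Gamma^+(f,g)|\leq C\|g\|\|f\|_{L^2_v}$. Together with $|Rf|\leq C\nu\|f\|_{L^2_v}$ this gives \eqref{eq:L2Linf}.

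Finally $w'\leq ww_*$, so $\sqrt{\mu_*}/w\leq C/w'$. Exchanging pre- and post-collisional velocities,
\[
\int w^{-1}|\Gamma^+(f,f)|\ud v\leq C\iint|v-v_*|\,w^{-1}|f||f_*|\ud v_*\ud v,
\]
and \eqref{eq:GammaL1} follows from \eqref{eq:easy}.
\end{proof}

In particular $\|S(t)g\|\leq e^{Ct}\|g\|$, and
\begin{equation}\label{eq:h}
\|\Gamma(f)/\nu\|\leq C\|f\|\,[f],\qquad\|h/\nu\|\leq C(1+\iota\|f\|)\,[f].
\end{equation}

\subsection{Local solutions and their splitting}

\begin{prop}\label{prop:local}
There are constructive $\eps_1,t_1>0$ such that, if $F_0\geq0$ and $\|f_0\|\leq\eps_1$, then \eqref{eq:main} has a mild solution on $[0,t_1]$ with $\|f(t)\|\leq2\|f_0\|$. Two mild solutions which agree at a time when $\|f\|\leq\eps_1$ also agree for a short time afterwards.
\end{prop}

\begin{proof}
We use the usual scheme. Let $f^0=0$, $f^{n+1}(0)=f_0$ and
\[
\big(\partial_t+v\cdot\nabla_x+\sigma(\nu+Rf^n)\big)f^{n+1}=\sigma\big(Kf^n+\Gamma^+(f^n,f^n)\big).
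\]
Then $F^{n+1}$ solves the same damped transport equation with source $\sigma Q^+(F^n,F^n)$, where $Q^+$ is the gain part of $Q$. So $F^{n+1}\geq0$. Suppose $\|f^n\|\leq2\|f_0\|$ on $[0,t_1]$. For small $\eps_1$ and $t_1$ we get $|Rf^n|\leq\nu/2$ and $\|f^{n+1}\|\leq(1+Ct_1)\|f_0\|\leq2\|f_0\|$.

With $d=f^n-f^{n-1}$, the difference $f^{n+1}-f^n$ solves the equation with source $\sigma(Kd+\Gamma^+(d,f^n+f^{n-1})-f^nRd)$. We use \eqref{eq:gain} for the first two terms, and \eqref{eq:easy} and \eqref{eq:exact} for the third. This gives
\[
\sup_{[0,t_1]}\|f^{n+1}-f^n\|\leq C(t_1+\eps_1)\sup_{[0,t_1]}\|d\|,
\]
so the scheme converges.

Any mild solution has $\nu+Rf\geq0$, hence $\|f(t)\|\leq\|f(t_0)\|+C\int_{t_0}^t(\|f\|+\|f\|^2)\ud s$. If $\|f(t_0)\|\leq\eps_1$, the norm therefore stays below $2\eps_1$ for a short time, and the estimate on differences gives uniqueness.
\end{proof}

The next lemma separates the particles which have collided since a time $t_0$ from the others.

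\begin{lemma}\label{lem:split}
Let $f$ solve \eqref{eq:f} on $[t_0,t]$, with $|\iota Rf|\leq\nu/2$. Write $f=u+r$, where
\[
\big(\partial_t+v\cdot\nabla_x+\sigma(\nu+\iota Rf)\big)u=0,\qquad u(t_0)=f(t_0).
\]
Then for $s\in[t_0,t]$
\[
w|u(s)|\leq\|f(t_0)\|\,E(s-t_0)^{1/2},\qquad\|\nu r(s)\|\leq C\sup_{[t_0,s]}(1+\iota\|f\|)\,[f].
\]
\end{lemma}

\begin{proof}
The damping is at least $\sigma\nu/2$, which gives the first bound. The function $r$ solves the same equation with zero initial value and source $\sigma(Kf+\iota\Gamma^+(f,f))$. Apply \eqref{eq:gain} and \eqref{eq:exact} with $\gamma=1/2$.
\end{proof}

\section{Proof of Theorem \ref{thm:small}}\label{sec:small}

\subsection{Decay of the damped free flow}

The following lemma takes the place of the GCC. Define the set of bad velocities
\[
\mathcal V(t,x)=\Big\{v\in\R^3:\int_t^{2t}\sigma(x-sv)\ud s\leq\frac{\sbar t}2\Big\}.
\]

\begin{lemma}\label{lem:depth}
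For all $x\in\T^3$, $v_0\in\R^3$ and $\rho,t>0$,
\begin{equation}\label{eq:bad}
|\mathcal V(t,x)\cap B(v_0,\rho)|\leq C\rho^2/t.
\end{equation}
Consequently
\begin{equation}\label{eq:free}
\big[w^{-1}E(t)^{1/2}\big]\leq\frac C{1+t},\qquad p(t)\leq\frac C{1+t}.
\end{equation}
\end{lemma}

\begin{proof}
Put $T=\rho t$. If $T\leq2$, then \eqref{eq:bad} follows from the volume of the ball, so let $T\geq2$. We claim that the measure
\[
\mathfrak m=\sum_{k\in\Z^3\setminus\{0\}}\int_T^{2T}\delta_{sk}\ud s
\]
gives mass at most $C$ to every ball $B(\zeta,1)$. Let $\ell=2|\zeta|/T$, and suppose that $sk\in B(\zeta,1)$ for some $s\in[T,2T]$ and $k\neq0$. Since $s|k|\geq2$, we have $s|k|/2\leq|\zeta|\leq3s|k|/2$. Thus $\ell/6\leq|k|\leq\ell$, and in particular $\ell\geq1$. Moreover $k$ is within distance $1/2$ of the line $\R\zeta$. There are at most $C\ell$ such lattice points, and each contributes at most $2/|k|\leq12/\ell$. This proves the claim.

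Let $g\in C_c^\infty(B(0,1))$ and $\hat g(\zeta)=\int g(\xi)e^{-2\pi i\zeta\cdot\xi}\ud\xi$. By the claim and the embedding $H^2\subset L^\infty$ on unit cubes,
\[
\int|\hat g|^2\ud\mathfrak m\leq C\|\hat g\|_{H^2(\R^3)}^2\leq C\|g\|_{L^2}^2.
\]
Expanding $\sigma$ in Fourier series gives
\[
\int g(\xi)(\sigma-\sbar)\big(x-s(v_0+\rho\xi)\big)\ud\xi=\sum_{k\neq0}\hat\sigma(k)e^{2\pi ik\cdot(x-sv_0)}\hat g(\rho sk).
\]
We average over $s\in[t,2t]$. By the Cauchy--Schwarz inequality the result has modulus at most
\[
\|\sigma\|_{L^2}\Big(\frac1T\int|\hat g|^2\ud\mathfrak m\Big)^{1/2}\leq CT^{-1/2}\|g\|_{L^2}.
\]
By duality,
\[
\int_{B(v_0,\rho)}\Big|\frac1t\int_t^{2t}\sigma(x-sv)\ud s-\sbar\Big|^2\ud v\leq\frac{C\rho^3}T=\frac{C\rho^2}t,
\]
and \eqref{eq:bad} is Chebyshev's inequality.

Summing \eqref{eq:bad} over the shells $2^{-j-1}<|\xi-v|\leq2^{-j}$ shows that the integral of $|\xi-v|^{-1}$ over $\mathcal V(t,x)\cap B(v,1)$ is at most $C/t$. Outside $\mathcal V(t,x)$ we have $E(2t,x,\cdot)\leq e^{-ct}$. This gives the first bound in \eqref{eq:free}, and the second follows by \eqref{eq:easy}.
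\end{proof}

\subsection{From $L^2$ to the weak norm}

\begin{lemma}\label{lem:mix}
Let $\delta\in(0,1)$, and let $f$ solve \eqref{eq:f} on $J=[t-1/\delta,t]$ with $\|f\|\leq A$. Put
\[
Z=(1+\iota A)\Big(\delta A+\delta^{-\beta-4}\sup_J\|f\|_2\Big).
\]
Then $|Rf(t)|\leq CZ\nu$. If $|\iota Rf|\leq\nu/2$ on $J$, then also $[f(t)]\leq CZ$.
\end{lemma}

\begin{proof}
Let $\mathcal I(x,v)=\int_{B(v,1)}|\xi-v|^{-1}w(\xi)|f(t,x,\xi)|\ud\xi$. Suppose first that $|v|\leq1/\delta$, and insert \eqref{eq:duhamel} with $t_0=t-1/\delta$. By \eqref{eq:free} the first term contributes at most $C\delta A$ to $\mathcal I$. By \eqref{eq:h}, and since $\nu(\xi)\leq C/\delta$, the times $s\leq\delta^2$ contribute at most $C(1+\iota A)\delta A$.

For $s\in[\delta^2,1/\delta]$ let $\Phi(y)=\|f(t-s,y,\cdot)\|_{L^2_v}$. By \eqref{eq:L2Linf}, $|h(t-s,y,\xi)|\leq C(1+\iota A)\Phi(y)$. Viewing $\Phi$ as a periodic function,
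\[
\int_{B(v,1)}\frac{\Phi(x-s\xi)}{|\xi-v|}\ud\xi\leq C\Big(s^{-3}\int_{B(x-sv,s)}\Phi^2\ud y\Big)^{1/2}\leq C\delta^{-3}\|f(t-s)\|_2.
\]
As $w(\xi)\leq C\delta^{-\beta}$, we obtain $\mathcal I\leq CZ$ for $|v|\leq1/\delta$. The first assertion follows, because
\[
\frac{|Rf|}\nu\leq C\int\jp\xi\sqrt\mu\,|f|\ud\xi\leq C\sup_{|v|\leq1/\delta}\mathcal I+C\delta A.
\]

For $|v|>1/\delta$ we use Lemma \ref{lem:split} on $J$. The part $u$ contributes at most $C\delta A$ by \eqref{eq:free}. The part $r$ contributes at most $C(1+\iota A)\delta A$, since $\nu(\xi)\geq c/\delta$.
\end{proof}

\begin{lemma}\label{lem:bounded}
For all $t\geq0$ we have $\|S(t)g\|\leq C\|g\|$.
\end{lemma}

\begin{proof}
Let $f(s)=S(s)g$ and $M=\sup_{[0,t]}\|f\|<\infty$. By \eqref{eq:energy}, $\|f(s)\|_2\leq C\|g\|$. Lemma \ref{lem:mix} gives $[f(s)]\leq C\delta M+C\delta^{-\beta-4}\|g\|$ for $1/\delta\leq s\leq t$. By Lemma \ref{lem:split} with $t_0=1/\delta$,
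\[
M\leq e^{C/\delta}\|g\|+C\delta M+C\delta^{-\beta-4}\|g\|.
\]
Choose $\delta$ with $C\delta\leq1/2$.
\end{proof}

\subsection{Control of the hydrodynamic fields}

We now use the lattice of velocities joining two points. Write $\|g\|_-^2=\iint g^2\jp v^{-1}\ud x\ud v$. The next estimate plays the role of a weak Poincar\'e inequality in the sense of \cite{RW}.

\begin{lemma}\label{lem:obs}
There is a constructive $T_0\geq1$ with the following property. Let $\|g\|<\infty$, $\Pi g=0$ and $f(t)=S(t)g$. Then for all $T\geq T_0$
\[
\|g\|_-^2\leq CT\int_0^{4T}D(t)\ud t+\frac CT\|g\|^2.
\]
\end{lemma}

\begin{proof}
Let $\mathcal D=\int_0^{4T}D\ud t$ and $a=\mathbf Pf$. We have
\[
f(t,x+tv,v)-g(x,v)=-\int_0^t(\sigma Lf)(s,x+sv,v)\ud s.
\]
Since $Lf=L(f-a)$, we have $\|\sigma Lf\|_-^2\leq CD$. For $t\leq4T$, the squared norm $\|\cdot\|_-^2$ of the left side is therefore at most $CT\mathcal D$. Replacing $f$ by $a$ costs at most $C\mathcal D$ after multiplication by $\sigma$ and integration in time. So
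\begin{equation}\label{eq:obs1}
\int_0^{4T}\!\!\iint\sigma(x+tv)\,|g(x,v)-a(t,x+tv,v)|^2\,\frac{\ud x\ud v}{\jp v}\ud t\leq CT^2\mathcal D.
\end{equation}
Comparing two times on the same line, we deduce that
\begin{equation}\label{eq:obs2}
\int_0^T\!\!\int_{2T}^{4T}\!\!\iint\sigma(x+sv)\sigma(x+tv)\,|a(t,x+tv,v)-a(s,x+sv,v)|^2\,\frac{\ud x\ud v}{\jp v}\ud t\ud s\leq CT^3\mathcal D.
\end{equation}

Fix $s,t$ and put $\tau=t-s\geq T$. We first change $x$ to $y=x+sv$, which we represent in $[0,1)^3$. We then write $y+\tau v=z+k$ with $z\in[0,1)^3$ and $k\in\Z^3$. The integral in $(x,v)$ becomes
\begin{equation}\label{eq:lattice}
\iint\sigma(y)\sigma(z)\,\frac1{\tau^3}\sum_{k\in\Z^3}\frac{b(v_k)^2}{\jp{v_k}}\ud y\ud z,\qquad v_k=\frac{z-y+k}\tau,
\end{equation}
where $b=a(t,z,\cdot)-a(s,y,\cdot)\in\mathcal N$. For $b\in\mathcal N$ the gradient of $b^2/\jp v$ is bounded by $C\|b\|_{L^2_v}^2e^{-|v|^2/4}$. Hence the Riemann sum in \eqref{eq:lattice} differs from $\int b^2\jp v^{-1}\ud v$ by at most $C\|b\|_{L^2_v}^2/\tau$. As $\mathcal N$ has finite dimension, the Riemann sum is at least $c\|b\|_{L^2_v}^2$ once $T_0$ is large.

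Define
\[
m=\frac1{\sbar T}\int_0^T\!\!\int\sigma(y)a(s,y,\cdot)\ud y\ud s\in\mathcal N.
\]
By Lemma \ref{lem:bounded}, $\|m\|\leq C\|g\|$. By \eqref{eq:obs2} and Jensen's inequality in $(s,y)$,
\[
\int_{2T}^{4T}\!\!\int\sigma(z)\|a(t,z,\cdot)-m\|_{L^2_v}^2\ud z\ud t\leq CT^2\mathcal D.
\]
We may thus replace $a$ by $m$ in \eqref{eq:obs1} for $t\in[2T,4T]$:
\[
\iint\Big(\int_{2T}^{4T}\sigma(x+tv)\ud t\Big)|g(x,v)-m(v)|^2\,\frac{\ud x\ud v}{\jp v}\leq CT^2\mathcal D.
\]
The bracket is at least $\sbar T$ unless $-v\in\mathcal V(2T,x)$. On that set we use $|g-m|\leq C\|g\|/w$ and \eqref{eq:bad} with $\rho=1$. This gives $\|g-m\|_-^2\leq CT\mathcal D+C\|g\|^2/T$. Finally $m=\Pi(m-g)$, so $\|m\|_-\leq C\|g-m\|_-$.
\end{proof}

\begin{prop}\label{prop:contraction}
For every $\delta>0$ there is a constructive $\Lambda\geq1$ such that $[S(\Lambda)(I-\Pi)g]\leq\delta\|g\|$ for all $g$.
\end{prop}

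\begin{proof}
By \eqref{eq:easy} we may assume that $\Pi g=0$ and $\|g\|=1$. Let $f(t)=S(t)g$, let $t$ be large, and put $T=t^{1/3}$. By \eqref{eq:energy}, $[0,t]$ contains an interval $[t_0,t_0+4T]$ on which the integral of $D$ is at most $CT/t$. Lemmas \ref{lem:bounded} and \ref{lem:obs} give $\|f(t_0)\|_-^2\leq Ct^{-1/3}$. Hence
\[
\|f(t)\|_2^2\leq\|f(t_0)\|_2^2\leq\|f(t_0)\|_-\,\|\jp v^{1/2}f(t_0)\|_2\leq Ct^{-1/6}.
\]
Now apply Lemma \ref{lem:mix} with $\iota=0$, choosing first its parameter small and then $t=\Lambda$ large.
\end{proof}

\subsection{Iteration argument and algebraic decay}

Proposition \ref{prop:contraction} cannot be iterated directly, since it involves two different norms. Lemma \ref{lem:split} supplies the way back from $[\,\cdot\,]$ to $\|\cdot\|$.

\begin{prop}\label{prop:rate}
For every $A_0\geq1$ there are constructive $\eta,C_1>0$ with the following property. Let $f$ solve \eqref{eq:f} on $[0,T]$, with $\Pi f=0$, $\|f\|\leq A\leq A_0$ and $[f]\leq\eta$. Then $|Rf|\leq\nu/2$, and
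\[
[f(t)]\leq\frac{C_1A}{1+t},\qquad0\leq t\leq T.
\]
\end{prop}

\begin{proof}
In this proof $C$ may depend on $A_0$, but not on $\delta$, $\Lambda$ or $\eta$. By \eqref{eq:easy}, $|Rf|\leq\nu/2$ if $\eta$ is small. Let $H(t)=\sup_{[t,T]}[f]$, and let $\delta,\Lambda$ be as in Proposition \ref{prop:contraction}.

Fix $t\in[4\Lambda,T]$ and write $f=u+r$ as in Lemma \ref{lem:split}, with $t_0=t/2$. For $s\in[t-\Lambda,t]$ we have $s-t_0\geq t/4$. So that lemma and \eqref{eq:free} give
\[
[u(s)]\leq CA/t,\qquad\|r(s)\|\leq2A,\qquad\|\nu r(s)\|\leq CH(t/2).
\]
Since $\Gamma^+$ is symmetric, $r$ solves $(\partial_t+v\cdot\nabla_x+\sigma L)r=\sigma G$, where
\[
G=Ku+\iota\big(\Gamma^+(u,f+r)+\Gamma^+(r,r)-rRf\big).
\]
By \eqref{eq:easy} and \eqref{eq:gain}, $\|G\|\leq CA/t+C\eta H(t/2)$ on $[t-\Lambda,t]$. As $\Pi r=-\Pi u$, Duhamel's formula reads
\[
r(t)=S(\Lambda)(I-\Pi)r(t-\Lambda)-\Pi u(t-\Lambda)+\int_{t-\Lambda}^tS(t-s)\sigma G(s)\ud s.
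\]
We bound the three terms by Proposition \ref{prop:contraction}, \eqref{eq:easy} and Lemma \ref{lem:bounded} respectively. Adding $[u(t)]$, we get
\[
[f(t)]\leq C(\delta+\Lambda\eta)H(t/2)+C\Lambda A/t.
\]
Choose $\delta$, which fixes $\Lambda$, and then $\eta$, so that $C(\delta+\Lambda\eta)\leq1/4$. The right side is nonincreasing in $t$, so it also bounds $H(t)$. Thus
\[
tH(t)\leq\frac12\cdot\frac t2H(t/2)+C\Lambda A,\qquad4\Lambda\leq t\leq T.
\]
Since $H\leq2\pi A$, induction over dyadic intervals shows that $(1+t)H(t)\leq C_1A$.
\end{proof}

A bound on $[f]$ gives a pointwise bound. Indeed, by \eqref{eq:duhamel} with $t_0=t/2$, \eqref{eq:h} and \eqref{eq:exact},
\begin{equation}\label{eq:pointwise}
w|f(t)|\leq\|f(t/2)\|\,E(t/2)+C\sup_{[t/2,t]}(1+\iota\|f\|)\,[f].
\end{equation}
For $\iota=0$, Lemma \ref{lem:bounded} shows that the smallness assumption in Proposition \ref{prop:rate} is met after multiplying $f$ by a constant. We have therefore proved for the linearised equation that
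\begin{equation}\label{eq:linear}
[S(t)(I-\Pi)g]\leq\frac{C\|g\|}{1+t},\qquad w|S(t)(I-\Pi)g|\leq C\|g\|\Big(E(t/2)+\frac1{1+t}\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Condition \eqref{eq:moments} says that $\Pi f_0=0$. Take $\eta$ from Proposition \ref{prop:rate} with $A_0=1$, and let $A_*=\min(1,\eps_1,\eta/2\pi)$. Suppose that a solution satisfies $\|f\|\leq A\leq A_*$ on $[0,T]$. By Proposition \ref{prop:rate} and Lemma \ref{lem:split}, there is a constant $C_2$ such that
\begin{equation}\label{eq:boot}
\|f(t)\|\leq\|f(t_0)\|+\frac{C_2A}{1+t_0},\qquad0\leq t_0\leq t\leq T.
\end{equation}
Set $t_0=4C_2$, $M=2^{1+t_0/t_1}$, $\eps_0=A_*/(4M)$ and $A=4M\eps$.

Repeated use of Proposition \ref{prop:local} gives a mild solution on $[0,t_0]$ with $\|f\|\leq M\eps=A/4$. Suppose that it extends to $[0,T]$ with $\|f\|\leq A$. Then \eqref{eq:boot} gives $\|f(T)\|\leq A/2$, so by Proposition \ref{prop:local} it extends to $[0,T+t_1]$ with $\|f\|\leq A$. The solution is thus global, and it is unique because $A\leq\eps_1$. Proposition \ref{prop:rate}, \eqref{eq:pointwise} and \eqref{eq:easy} give \eqref{eq:decay}.
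\end{proof}

\section{Proof of Theorem \ref{thm:large}}\label{sec:large}

In this section $F$ is a global mild solution with $\Pi f=0$ and $\|f\|\leq A$, and constants may depend on $A$. In particular $0\leq F\leq C\sqrt\mu/w$.

\begin{lemma}\label{lem:qual}
We have $\|f(t)\|_2\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
We use three known results.
\begin{itemize}
\item[(a)] If $F_n$ and $(\partial_t+v\cdot\nabla_x)F_n$ are bounded in $L^2_{\rm loc}$, then $\int F_n\psi\ud v$ is relatively compact in $L^2_{\rm loc}(\ud t\ud x)$ for each $\psi\in C_c^\infty(\R^3)$ \cite{GLPS}.
\item[(b)] If $G\geq0$, $\jp v^2G\in L^1(\R^3)$ and $G'G'_*=GG_*$ almost everywhere, then $G$ is zero or a Maxwellian; see \cite{Lions,Villani}.
\item[(c)] The gain term satisfies $\|\nabla_vQ^+(G,G)\|_{L^2_v}\leq C\|\jp v^2G\|_{L^2_v}^2$ \cite{BD}.
\end{itemize}

\emph{Step 1: entropy production.} For $\delta\in(0,1)$ put $F_\delta=F+\delta\mu$. The chain rule along characteristics gives
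\[
\iint F_\delta\log F_\delta\ud x\ud v\,\Big|_0^t=\int_0^t\!\!\int\sigma\iiint\B\,FF_*\,(\log F_\delta'-\log F_\delta)\ud\omega\ud v_*\ud v\ud x\ud s.
\]
Let $\delta\to0$, using monotone convergence for the term with $\log F_\delta'$ and dominated convergence for the others. The left side is bounded uniformly in $t$. After symmetrisation in $(v,v_*)$ the integrand is $\frac12\B\,X\log(X'/X)$, with $X=FF_*$ and $X'=F'F'_*$. Now $X\log(X'/X)\leq X'-X-(\sqrt{X'}-\sqrt X)^2$, and $\B(X'-X)$ has integral zero. Therefore
\begin{equation}\label{eq:entropy}
\int_0^\infty\!\!\int\sigma\,\Theta(F)\ud x\ud t<\infty,\qquad\Theta(F)=\iiint\B\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2\ud\omega\ud v_*\ud v.
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\|Q(F,F)\|_{L^1_v}\leq\iiint\B\,|F'F'_*-FF_*|\ud\omega\ud v_*\ud v\leq C\,\Theta(F)^{1/2}.
\end{equation}

\emph{Step 2: the weak limit.} Let $t_n\to\infty$, $F_n(t)=F(t_n+t)$ and $\Sigma=\{\sigma>0\}$. Along a subsequence $F_n$ converges weakly-$*$, on bounded time intervals, to some $G$. We apply (a) to a countable dense family of test functions and use \eqref{eq:entropy}. After a further extraction, for almost every $(t,x)\in\R\times\Sigma$,
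\begin{equation}\label{eq:ae}
F_n(t,x,\cdot)\rightharpoonup G(t,x,\cdot)\ \text{ in }L^2(\R^3),\qquad\Theta(F_n(t,x,\cdot))\to0.
\end{equation}
At such a point the tensor products $F_nF_{n*}$ converge weakly to $GG_*$, and so $F_n'F_{n*}'$ converges weakly to $G'G'_*$. By \eqref{eq:CS} and (b), $G(t,x,\cdot)$ is zero or a Maxwellian. We take the representative which is continuous in $v$ at these points.

By \eqref{eq:entropy} and \eqref{eq:CS}, $G$ solves the free transport equation, so $G(t,x,v)=G_0(x-tv,v)$. The change of variables leading to \eqref{eq:lattice} shows that, for almost all $(s,y)$ and $(t,z)$ in $\R\times\Sigma$,
\[
G(t,z,v_k)=G(s,y,v_k)\qquad\text{for every }v_k=\frac{z-y+k}{t-s},\quad k\in\Z^3.
\]
Either both functions are zero, or their logarithms are polynomials which agree on a lattice. In both cases they coincide. Hence $G$ equals a fixed function $M(v)$ on $\R\times\Sigma$, which is zero or a Maxwellian. By \eqref{eq:bad} almost every trajectory spends positive time in $\Sigma$, so $G=M$ almost everywhere. The conservation laws force $M=\mu$.

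\emph{Step 3: strong convergence.} Fix $(t,x)\in\R\times\Sigma$ at which \eqref{eq:ae} holds with limit $\mu$. We have
\[
(\nu+Rf_n)F_n=Q^+(F_n,F_n)-Q(F_n,F_n).
\]
The right side is relatively compact in $L^1_{\rm loc}(\R^3)$ by (c) and \eqref{eq:CS}. By weak convergence, $Rf_n\to0$ locally uniformly in $v$. Hence $F_n(t,x,\cdot)\to\mu$ in $L^1_{\rm loc}$, and since $|f_n|\leq A/w$ we get $\|f_n(t,x,\cdot)\|_{L^2_v}\to0$.

By \eqref{eq:L2Linf}, $\sigma h(t_n+\cdot)\to0$ almost everywhere. This sequence is dominated by $C\nu/w\in L^2$. So \eqref{eq:duhamel} on $[t_n-T,t_n]$ and \eqref{eq:free} give $\limsup_n\|f(t_n)\|_2\leq CT^{-1/2}$ for every $T$. Every sequence $t_n\to\infty$ thus has a subsequence along which $\|f(t_n)\|_2\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
By Lemma \ref{lem:qual} and the first assertion of Lemma \ref{lem:mix}, $Rf(t)/\nu\to0$ uniformly. The second assertion then applies for large $t$, and gives $[f(t)]\to0$. So Proposition \ref{prop:rate}, with $A_0=\max(1,A)$, applies from some time on. It follows that $[f(t)]\leq C/(1+t)$ for all $t\geq0$. We conclude by \eqref{eq:pointwise} and \eqref{eq:easy}.
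\end{proof}

\section{Sharp decay estimates and the regimes \textbf{(R1)}--\textbf{(R3)}}\label{sec:sharp}

\subsection{Proof of Theorem \ref{thm:sharp}}

We work with the norm
\[
\|g\|_Y=\iint w^{-1}|g|\ud x\ud v=\sup\Big\{\iint g\varphi\ud x\ud v:\|\varphi\|\leq1\Big\},
\]
which is finite on $L^2$ and controls $\|\sqrt\mu\,g\|_{L^1}$. For this norm $U(t)$ is a contraction, and $K$ and $\Pi$ are bounded by symmetry.

\begin{lemma}\label{lem:dual}
For $g\in L^2$ and $t\geq0$,
\begin{align}
\|S(t)(I-\Pi)g\|_Y&\leq C\|U(t/2)g\|_Y+\frac C{1+t}\|g\|_Y,\label{eq:Y1}\\
\|S(t)(I-\Pi)Kg\|_Y&\leq\frac C{1+t}\|g\|_Y.\label{eq:Y2}
\end{align}
\end{lemma}

\begin{proof}
The adjoint $S(t)^*$ solves the linearised equation with $v\cdot\nabla_x$ replaced by $-v\cdot\nabla_x$. The reflection $v\mapsto-v$ turns it into the semigroup $S(t)$ associated with $-\bar v$. So $S(t)^*$ satisfies \eqref{eq:linear}, with $E(t,x,v)$ replaced by $E^*(t,x,v)=E(t,x+tv,v)$. Since $\iint w^{-1}E^*(t)|g|=\|U(t)g\|_Y$, the second bound in \eqref{eq:linear} gives \eqref{eq:Y1}. The first bound and \eqref{eq:gain} give $\|KS(t)^*(I-\Pi)\varphi\|\leq C\|\varphi\|/(1+t)$, which is dual to \eqref{eq:Y2}.
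\end{proof}

From now on $p(t)\leq C_0(1+t)^{-\alpha}$, and constants may depend on $\alpha$ and $C_0$. Put
\[
p_w(t)=\|U(t)w^{-1}\|_Y=\iint w^{-2}E(t)\ud x\ud v,\qquad q(t)=\|U(t)(\sigma\nu w^{-1})\|_Y.
\]

\begin{lemma}\label{lem:pq}
We have $p_w(t)\leq C(1+t)^{-\alpha}$ and $q(t)\leq C(1+t)^{-1-\alpha}$. Moreover $\|\sigma\nu\,U(t)w^{-1}\|_Y=q(t)$ for almost every $t$.
\end{lemma}

\begin{proof}
For an integer $n\geq1$ we have $E(t,x,v)=\prod_{j=0}^{n-1}E(t/n,x-jtv/n,v)$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\int E(t,x,v)^{1/n}\ud x\leq\int E(t/n,x,v)\ud x.
\end{equation}
Let $\rho=2^i$ with $i\geq0$, and $v=\rho\xi$ with $|\xi|\leq1$. If $i\geq1$, assume also that $|\xi|\geq1/2$. There is a fixed integer $n$ such that $\nu(v)/\rho\geq\nu(\xi)/n$ in all these cases. Then
\[
\nu(v)\int_0^t\sigma(x-sv)\ud s=\frac{\nu(v)}\rho\int_0^{\rho t}\sigma(x-s\xi)\ud s\geq\frac{\nu(\xi)}n\int_0^t\sigma(x-s\xi)\ud s,
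\]
that is, $E(t,x,v)\leq E(t,x,\xi)^{1/n}$. As $\mu\geq c$ on the unit ball, \eqref{eq:holder} gives $p_w(t)\leq C\sum_i2^{i(3-2\beta)}p(t/n)$. This is the first bound.

Differentiating $p_w$ shows that $q=-p_w'$ almost everywhere. The function $q$ is bounded and nonincreasing, so $q(t)\leq2p_w(t/2)/t$, and the second bound follows. Finally we also have $p_w=\iint w^{-2}E^*$, and differentiating this expression gives $-p_w'(t)=\|\sigma\nu\,U(t)w^{-1}\|_Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(i) We have shown that $\|f(t)\|+(1+t)[f(t)]\leq C\eps$, with the convention of the statement for large solutions. By \eqref{eq:h},
\begin{equation}\label{eq:hdecay}
|h(s)|+|\Gamma(f(s))|\leq\frac{C\eps}{1+s}\,\nu w^{-1}.
\end{equation}
It suffices to consider large $t$. Let $N(t)=\sup_{s\geq t}\|f(s)\|_Y$ and $\gamma(s)=\|\sigma\Gamma(f(s))\|_Y$. We first prove that
\begin{equation}\label{eq:gamma}
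\int_{s_0}^{s_0+1}\gamma(s)\ud s\leq\frac CtN(t/2),\qquad s_0\geq t/2.
\end{equation}
Integration along characteristics gives $\int_0^\infty\|\sigma\nu\,U(s)g\|_Y\ud s\leq\|g\|_Y$. So by \eqref{eq:GammaL1} and \eqref{eq:duhamel},
\[
\int_{s_0}^{s_0+1}\gamma\leq\frac Ct\int_{s_0}^{s_0+1}\|\sigma\nu f\|_Y\leq\frac Ct\Big(\|f(s_0)\|_Y+\int_{s_0}^{s_0+1}\big(\|\sigma Kf\|_Y+\gamma\big)\Big).
\]
The integral of $\gamma$ is finite, and for large $t$ it is absorbed by the left side. This proves \eqref{eq:gamma}.

Let $f_c(t)=f(t)-U(t)f_0$. Since $\Pi f=0$,
\begin{equation}\label{eq:decomp}
f(t)=(I-\Pi)U(t)f_0+(I-\Pi)f_c(t).
\end{equation}
The function $f_c$ solves the linearised equation with source $K\sigma U(t)f_0+\sigma\Gamma(f)$. Hence $(I-\Pi)f_c(t)=J_1+J_2+J_3$, where
\begin{gather*}
J_1=S(t/2)(I-\Pi)f_c(t/2),\qquad J_2=\int_{t/2}^tS(t-s)(I-\Pi)K\sigma U(s)f_0\ud s,\\
J_3=\int_{t/2}^tS(t-s)(I-\Pi)\sigma\Gamma(f(s))\ud s.
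\end{gather*}

For $J_1$, note that $U(t/4)f_c(t/2)=\int_0^{t/2}U(3t/4-s)(\sigma h(s))\ud s$. By \eqref{eq:hdecay} this has norm at most $C\eps\,q(t/4)\log t$ in $Y$. Also $\|f_c(t/2)\|_Y\leq N(t/2)+C\eps\,p_w(t/2)$. So \eqref{eq:Y1} and Lemma \ref{lem:pq} give
\[
\|J_1\|_Y\leq Ct^{-1}N(t/2)+C\eps\,t^{-1-\alpha}\log t.
\]
For $J_2$, \eqref{eq:Y2} and Lemma \ref{lem:pq} give
\[
\|J_2\|_Y\leq C\eps\int_{t/2}^t\frac{q(s)}{1+t-s}\ud s\leq C\eps\,t^{-1-\alpha}\log t.
\]
For $J_3$ we use \eqref{eq:Y1} and put $\tau=t^{1-\theta}$. We bound $\|U((t-s)/2)(\sigma\Gamma(f(s)))\|_Y$ by $\gamma(s)$ when $t-s\leq\tau$. When $t-s>\tau$ we bound it by $C\eps\,t^{-1}q((t-s)/2)$, using \eqref{eq:hdecay}. With \eqref{eq:gamma} we obtain
\[
\|J_3\|_Y\leq C\,\frac{\tau+\log t}t\,N(t/2)+C\eps\,t^{-1}\tau^{-\alpha}.
\]
Since $1+\alpha(1-\theta)=\alpha+\theta$ and $\theta\leq1/2$, these three bounds add up to
\begin{equation}\label{eq:fc}
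\|(I-\Pi)f_c(t)\|_Y\leq Ct^{-\theta}N(t/2)+C\eps\,t^{-\alpha-\theta}.
\end{equation}
By \eqref{eq:decomp} and Lemma \ref{lem:pq} it follows that $N(t)\leq C\eps\,t^{-\alpha}+Ct^{-\theta}N(t/2)$. Starting from $N\leq C\eps$, finitely many iterations give $N(t)\leq C\eps\,t^{-\alpha}$. This proves \eqref{eq:rate}, and inserting it in \eqref{eq:fc} proves \eqref{eq:profile}.

(ii) Let $\chi(v)=\operatorname{sgn}((v_1-\bar v_1)(v_2-\bar v_2))$, so that $f_0=a\chi\sqrt\mu$. By symmetry $\Pi f_0=0$, and Theorem \ref{thm:small} applies. We test $F(t)-\mu$ against $\psi=\chi E(t)$, which is bounded by $1$. Since $E(2t,x,v)=E(t,x,v)E(t,x-tv,v)$, the Cauchy--Schwarz inequality in $x$ gives
\[
\iint\psi\sqrt\mu\,U(t)f_0=a\iint\mu E(t)^2\geq a\,p(2t).
\]
On the other hand $\|\Pi U(t)f_0\|\leq Ca\,p_w(t)$, so $|\iint\psi\sqrt\mu\,\Pi U(t)f_0|\leq Ca\,p_w(t)^2$. As $2\alpha\geq\alpha+\theta$, \eqref{eq:lower} follows from \eqref{eq:profile}.

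(iii) One implication is (i). For the other, suppose that the solution in (ii) satisfies $\|F(t)-\mu\|_{L^1}=O(t^{-\alpha})$. If $p(t)=O(t^{-\alpha'})$ with $1\leq\alpha'\leq\alpha$, then \eqref{eq:lower} with the exponent $\alpha'$ shows that
\[
p(t)=O\big(t^{-\alpha}+t^{-\alpha'-1/(1+\alpha)}\big).
\]
By Lemma \ref{lem:depth} we may start from $\alpha'=1$, and we reach $\alpha$ in finitely many steps.
\end{proof}

\subsection{Proof of Corollary \ref{cor}}

By Theorem \ref{thm:sharp} it suffices to show that $p(t)$ is comparable to $t^{-\alpha}$ for large $t$. Here the constants depend on $\sigma$.

In regime \textbf{(R1)} the upper bound is \eqref{eq:free}. If $\operatorname{dist}(k\cdot x-b,\Z)<\delta/2$ and $|k\cdot v|<\delta/(2t)$, then $E(t,x,v)=1$. Hence $p(t)\geq c/t$.

In regime \textbf{(R2)}, let $T,\kappa$ be as in Definition \ref{def:GCC}. For $|v|\geq T/t$,
\[
\int_0^t\sigma(x-sv)\ud s\geq\frac\kappa{|v|}\Big\lfloor\frac{t|v|}T\Big\rfloor\geq\frac{\kappa t}{2T}.
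\]
So $p(t)\leq Ct^{-3}+e^{-ct}$. If $\sigma=0$ on $B(x_0,2\delta)$, then $E(t)=1$ on $B(x_0,\delta)\times B(0,\delta/t)$, and so $p(t)\geq ct^{-3}$.

In regime \textbf{(R3)}, take $x_0=0$ and $x\in[-1/2,1/2]^3$. We claim that $t^{-1}\int_0^t\sigma(x-sv)\ud s$ is comparable to $\min(1,|x|+t|v|)^m$. The upper bound is clear, and so is the lower bound when $t|v|\leq|x|/2$. Otherwise let $\ell=\min(1,t|v|)$ and choose $i$ with $|v_i|\geq|v|/\sqrt3$. The proportion of times $s\in[0,t]$ at which $x_i-sv_i$ is within $\ell/20$ of $\Z$ is at most $\frac\ell{10}(1+\sqrt3/\ell)<1/2$. This proves the claim.

Up to an error $e^{-ct}$, we can therefore bound $p(t)$ above by $C\iint e^{-ct(|x|+t|v|)^m}\ud x\ud v\leq Ct^{-3-6/m}$. Conversely $E(t)\geq c$ when $|x|+t|v|\leq t^{-1/m}$, which gives the matching lower bound. \qed

\section{Comments on the rates}\label{sec:comments}

Evans and Moyano asked, for their linear model, what the optimal rates are and which $\sigma$ give the fastest and slowest relaxation. For \eqref{eq:main}, Theorem \ref{thm:sharp} answers this on the scale of powers of $t$. The slowest possible rate is $1/t$, and it occurs as soon as one slab is free of collisions, however thin it is. The exponent does not depend on the strength of the collisions: if $n\sigma_1\geq\sigma_2$ for some integer $n$, then \eqref{eq:holder} gives $p_{\sigma_1}(t)\leq p_{\sigma_2}(t/n)$.

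The rate does depend on the norm. Wherever $E(t,x,v)=1$, formula \eqref{eq:duhamel} reduces to $f(t,x,v)=f_0(x-tv,v)$. In regimes \textbf{(R1)} and \textbf{(R2)}, the solution of Theorem \ref{thm:sharp}(ii) therefore does not converge in $L^\infty$, and the term $E(t/2)$ cannot be removed from \eqref{eq:decay}. The same observation and the inequality $\|f\|_2^2\leq\|f\|\,\|f\|_Y$ show that $\|f(t)\|_2$ is of exact order $t^{-1/2}$ in \textbf{(R1)} and $t^{-3/2}$ in \textbf{(R2)}. The first of these is the rate in the lower bound of \cite{BS1}.

Several questions remain open. We have not optimised the constants, nor the gain $\theta$ in \eqref{eq:profile}. Theorem \ref{thm:large} assumes an a priori bound, and its constant is not constructive because of Lemma \ref{lem:qual}. Finally, we have not treated external potentials, which are allowed in the linear theories of \cite{HL,EM,DHHM}. Lemmas \ref{lem:depth} and \ref{lem:obs} both use that the characteristics are straight lines on a torus.

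\end{document}
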